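\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\bv}{\boldsymbol}
\newcommand{\E}{\mathbb E}
\newcommand{\Ent}{\mathcal E}
\newcommand{\HH}{H^{(k+1)}(x,\bv y,\bv z)}
\DeclareMathOperator{\Po}{Po}
\DeclareMathOperator{\Bi}{Bi}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Localized factorizations of integers in arbitrary boxes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\HH$ count the integers $n\le x$ that have a divisor $d_1\cdots d_k$ with $y_i<d_i\le z_i$. For every $k$ we find its order of magnitude, uniformly in $x$, $\bv y$ and $\bv z$, in terms of the mean value of an explicit linear program on a Poisson process. This extends results of Ford for $k=1$ and of Koukoulopoulos for $\bv z=2\bv y$. When the numbers $\log z_i$ are comparable, we obtain closed formulas for all long boxes, for all boxes with equal ratios $z_i/y_i$, and for a wide class of short boxes. In the last case the exponent of $\log\log z_i$ can vary continuously with the shape of the box.
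\end{abstract}

\section{Introduction}

Fix an integer $k\ge1$. Erd\H os's problem of counting the different entries of a multiplication table, posed in $k+1$ dimensions, leads to the function
$$\HH=|\{n\le x:\ d_1\cdots d_k\mid n\text{ for some integers }d_i\in(y_i,z_i]\}|.$$
For $k=1$, Ford \cite{F1} sharpened the bounds of Tenenbaum \cite{T} and found its order of magnitude for all $x,y,z$. Put $Q(u)=u\log u-u+1$. For $k\ge2$, Koukoulopoulos \cite{K1} proved that
\begin{equation}\label{old}
H^{(k+1)}(x,\bv y,2\bv y)\asymp_{k,c,\delta}\frac{x}{(\log y_1)^{Q(k/\log(k+1))}(\log\log y_1)^{3/2}}
\end{equation}
if $3\le y_1\le\dots\le y_k\le y_1^c$ and $x\ge2^{k+1}y_1\cdots y_k\,y_1^\delta$. In \cite{K2} he allowed $y_i$ of unrelated sizes, still with $\bv z=2\bv y$ and now with $x\ge 2^ky_1\cdots y_k\,y_k$. He found the order for $k\le5$, and for $k\ge6$ under a further condition on $\bv y$. Recent progress concerns $k=1$. Green and Sawhney \cite{GS} gave an asymptotic formula in the analogous problem for permutations and announced one for the multiplication table, and Ford, Gabdullin and Pratt \cite{FGP} counted integers with many divisors in $(y,2y]$. We know of no earlier sharp estimate for general $\bv z$ when $k\ge2$.

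In this paper the positions of the intervals, their lengths and the size of the cofactor are all arbitrary. We write $K=k+1$ and assume only that
\begin{equation}\label{hyp}
z_K:=\frac x{y_1\cdots y_k}\ge2^K,\qquad y_i\ge2,\qquad y_i+1\le z_i\le y_iz_K\quad(1\le i\le k).
\end{equation}
The last inequality costs nothing, since $d_i\le y_iz_K$ in any case. Put $\eta_i=\log(z_i/y_i)$, number the intervals so that $\eta_1\le\dots\le\eta_k$, and set
$$s_i=\log\eta_i\quad(i\le k),\qquad T_i=\log\log z_i\quad(i\le K),\qquad T=\max_{i\le K}T_i.$$

A \emph{colouring} of a finite set $\Pi\subset(0,T]$ is a map $\chi:\Pi\to\{1,\dots,K\}$ such that $\xi\le T_{\chi(\xi)}$ for all $\xi\in\Pi$. A \emph{frame} is a list $F=(D_i,t_i)_{i\le k}$, where $s_i\le t_i\le T$, $i\in D_i\subset\{1,\dots,i\}$, and any two of the sets $D_i$ are nested or disjoint. Put $|F|=t_1+\dots+t_k$, and let $\pi_F(t)$ be the partition of $\{1,\dots,K\}$ generated by the sets $D_i$ with $t_i<t$. Two colourings $\chi,\chi'$ are in the same \emph{$F$-class} if $\chi(\xi)$ and $\chi'(\xi)$ lie in the same block of $\pi_F(\xi)$ for every $\xi\in\Pi$. Let $\Phi(\Pi)$ be the largest total mass of a non-negative measure $\mu$ on the colourings of $\Pi$ such that
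\begin{equation}\label{LP}
\mu(\mathcal C)\le e^{|F|}\qquad\text{for every frame $F$ and every $F$-class $\mathcal C$.}
\end{equation}
This definition involves no arithmetic. From now on $\Pi$ is a Poisson process of intensity $1$ on $(0,T]$.

\begin{thm}\label{th1}
Let $k\ge1$. Uniformly under \eqref{hyp},
$$\HH\asymp_k\frac{x\log x}{\log z_1\cdots\log z_{k+1}}\;\E\,\Phi(\Pi).$$
\end{thm}

The main part of $\E\Phi$ is always given by a concave maximization in boundedly many variables. Let $\mathcal S=\{0,s_1,\dots,s_k,T_1,\dots,T_K\}$, and call the interval between two consecutive elements of $\mathcal S$ a \emph{gap}. A \emph{profile} is a function $\bv\lambda:(0,T]\to[0,\infty)^K$, constant on gaps, with $\lambda_i(t)=0$ for $t>T_i$. For $\bv u\in[0,\infty)^K$ write $u_B=\sum_{i\in B}u_i$, $u=u_1+\dots+u_K$ and
$$\Ent(\bv u,\pi)=\sum_{B\in\pi}u_B\log(u/u_B).$$

\begin{thm}\label{th2}
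We have $\log\E\Phi=M+O_k(\log(T+2))$, where
$$M=\max_{\bv\lambda}\min_F\Big\{|F|+\int_0^T\big(\Ent(\bv\lambda(t),\pi_F(t))-Q(\lambda(t))\big)\,dt\Big\}.$$
Here $\bv\lambda$ runs over the profiles and $F$ over the finitely many frames with all $t_i\in\mathcal S$.
\end{thm}

We now return to the setting of \eqref{old}, but with general $\bv z$. Thus we suppose that
\begin{equation}\label{comp}
\min_{i\le K}z_i\ge y^\delta,\qquad\text{where } y=\max_{i\le k}z_i\text{ and }\delta>0.
\end{equation}

\begin{thm}\label{th3}
Assume \eqref{hyp}, \eqref{comp} and $\eta_1\ge\log2$. Put $u_m=\eta_m/\eta_{m+1}$ for $m<k$ and $u_k=\eta_k/\log y$. Then
$$\HH\asymp_{k,\delta}x\prod_{m=1}^k\frac{u_m^{Q(m/\log(m+1))}}{(\log(2/u_m))^{3/2}}.$$
\end{thm}

For short boxes write $\eta_i=(\log y)^{-\beta_i}$. Given $1=\alpha_0\ge\alpha_1\ge\dots\ge\alpha_k\ge\frac12$, define $w_K=1$ and $w_i=(1+w_{i+1}^{1/\alpha_i})^{\alpha_i}$ for $i=k,\dots,1$. Let
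\begin{equation}\label{G}
G=\max_{\bv\alpha}\Big\{1-w_1+\sum_{i=1}^k(1+\beta_i)\alpha_i\Big\}.
\end{equation}

\begin{thm}\label{th4}
Assume \eqref{hyp}, \eqref{comp} and $\eta_k\le1$. Suppose that {\rm(i)} $\beta_k\ge\epsilon$ for a fixed $\epsilon>0$, or {\rm(ii)} $\beta_1\le\epsilon_k$, a small positive constant depending on $k$. If $\bv\alpha$ attains the maximum in \eqref{G}, then
$$\HH\asymp_{k,\delta,\epsilon}\frac{x\min\{1,\beta_1+1/\log\log y\}}{(\log y)^G}\prod_{i=1}^k\Big(1+(\alpha_{i-1}-\alpha_i)\sqrt{\log\log y}\Big)^{-\alpha_{i-1}}.$$
\end{thm}

For $k=1$ the exponents of $\log\log y$ that occur for fixed $\beta_1$ are $0$, $-\frac12$ and $-\frac32$. Already for $k=2$ they fill an interval (Remark \ref{rk}). For equal ratios we get a full analogue of \cite[Theorem 1(v)]{F1}, of which \eqref{old} is the case $\eta=\log2$.

\begin{cor}
Assume \eqref{hyp} and \eqref{comp}, and let $z_i=e^\eta y_i$ for all $i\le k$. Write $\eta=(\log y)^{-\beta}=u\log y$ and $\lambda=k(1+\beta)/\log(k+1)$. Then
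$$\frac{\HH}x\asymp_{k,\delta}\begin{cases}
\eta^k&\text{if }\lambda\ge k+1,\\[4pt]
\dfrac{\beta+1/\log\log y}{(1+(k+1-\lambda)\sqrt{\log\log y})(\log y)^{Q(\lambda)}}&\text{if }\beta\ge0,\ \lambda\le k+1,\\[12pt]
u^{Q(k/\log(k+1))}(\log(2/u))^{-3/2}&\text{if }\eta\ge1.
\end{cases}$$
\end{cor}

\begin{proof}
The last case follows from Theorem \ref{th3}. For the others use Theorem \ref{th4} with $\epsilon=\epsilon_k$. By Lemma \ref{kkt} below, $\alpha_1,\dots,\alpha_k$ have a common value $\alpha$. Hence $w_1=K^\alpha$, and the maximum in \eqref{G} occurs at $K^\alpha=\min\{\lambda,K\}$.
\end{proof}

Outside Theorems \ref{th3} and \ref{th4} we do not put the order of $\E\Phi$ in closed form; Theorem \ref{th2} evaluates it only up to a bounded power of $\log\log x$. We doubt that an elementary formula exists in general. For $k=2$, $\beta_2=0$ and $1>\alpha_1>\alpha_2$, a heuristic calculation produces a fractional moment of the probability that a random walk stays above a frozen random wall (compare \cite{MM}). We prove nothing about this.

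\medskip
{\bf Heuristic argument.} Represent each prime factor $p$ of $n$ by the point $\log\log p$. A factorization $n=d_1\cdots d_K$ is then a colouring. Within an $F$-class, the sum $\sum_{j\in D_i}\log d_j$ varies only through the primes below $\exp(e^{t_i})$, hence by about $e^{t_i}$. So the boxes with sides $\eta_1,\dots,\eta_k$ placed at the corresponding points $(\log d_1,\dots,\log d_k)$ cover a volume of at most about $e^{|F|}$. The largest volume compatible with all these restrictions is $\Phi$. Theorem \ref{th1} says that, on average, there is no other restriction.

The difficulty is that a second moment argument involves a sum over frames, whereas \eqref{LP} controls each frame separately. This threatens to cost a power of $\log\log x$. In \cite{F1,K1,K2} such losses are avoided by locating the extremal configurations and estimating integrals near them. Lemma \ref{key} avoids the loss without knowing those configurations. It shows that the points of $\Pi$ can be pushed to the right by a logarithmic amount at bounded cost.

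Several ingredients come from earlier work. The reduction to the volume $L(a)$ is due to Ford \cite{F1} and Koukoulopoulos \cite{K1,K2}. Bounds related to \eqref{LP} appear in \cite[Lemma 2.3]{K2}, and entropy conditions like those of Theorem \ref{th2} in the work of Ford, Green and Koukoulopoulos \cite{FGK}. The triangular elimination in Lemma \ref{second} and the small moment in Lemma \ref{unif} adapt \cite[Lemmas 3.5--3.7]{K1}. The nested exponents in \eqref{G} resemble those of Derrida's model \cite{De}.

\section{Preliminary results}

{\bf Notation.} Implied constants may depend on $k$ throughout. We write $P^+(n)$ and $P^-(n)$ for the largest and least prime factor, with $P^+(1)=1$ and $P^-(1)=\infty$, and $\tau_K$ for the $K$-fold divisor function. We put $N(I)=|\Pi\cap I|$, and $|\mu|$ is the total mass of $\mu$. The \emph{type} of a colouring is the vector that counts the points of each colour.

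The first lemma is a standard consequence of the fundamental lemma of the sieve \cite[Theorem 2.5]{HR} and partial summation.

\begin{lemma}\label{sieve}
Let $0<\delta\le\frac12$, let $\epsilon>0$ be small in terms of $\delta$, and let $z\ge2$. For $X\ge z^{1/5}$ there are $\asymp_\epsilon X/\log z$ integers $m\le X$ with $P^-(m)>z^\epsilon$. If $y\ge2$, $z-y\ge z^\delta$ and $a\le z^{\delta/4}$ is a positive integer, then
$$\sum_{y/a<m\le z/a,\ P^-(m)>z^\epsilon}\frac1m\asymp_{\delta,\epsilon}\frac{\log(z/y)}{\log z}.$$
\end{lemma}

For the moment regard $\eta_1,\dots,\eta_k>0$ and $z_1,\dots,z_K\ge2$ as independent parameters, and allow $k=0$. Call a factorization $a=a_1\cdots a_K$ \emph{admissible} if $P^+(a_i)\le z_i$ for all $i$. Its \emph{box} is $\prod_{i\le k}[\log a_i-\eta_i,\log a_i)$. Let $L(a)$ be the volume of the union of these boxes, a point having volume $1$ when $k=0$, and put
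$$S=\sum_{a\ge1}\frac{L(a)}a.$$
A maximal family of pairwise disjoint boxes has $\asymp L(a)/(\eta_1\cdots\eta_k)$ members, and their threefold dilates cover the union. A superscript $(i)$ means that the index $i\le k$ has been removed.

\begin{lemma}\label{LS}
{\rm(a)} $L(ab)\le\tau_K(b)L(a)$ for all $a,b$.

{\rm(b)} The sum $S$ changes by a bounded factor if we multiply some $\eta_i$ or $\log z_i$ by a bounded factor, or if we omit the $a$ having a prime factor in a set of primes with bounded reciprocal sum.

{\rm(c)} $\min\{\eta_i,(\log z_i)^{-K^2}\}\ll S/(S^{(i)}\log z_i)\ll\eta_i$.
\end{lemma}

\begin{proof}
An admissible factorization of $ab$ is a product of admissible factorizations of $a$ and $b$. This gives (a), and hence the assertion about omitted primes. To change $z_i$, omit the primes between its old and new values. To change $\eta_i$, cover the longer box by translates of the shorter one.

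For (c), put $L^*(a)=\sum_{d\mid a,\,P^+(d)\le z_i}L^{(i)}(a/d)$. Then $\sum L^*(a)/a\asymp S^{(i)}\log z_i$ and $L(a)\le\eta_iL^*(a)$, which gives the upper bound. Equality holds in the last inequality unless $uv\mid a$ for some $u\ne v$ with $P^+(uv)\le z_i$ and $|\log(u/v)|<\eta_i$. By monotonicity we may assume $\eta_i\le c(\log z_i)^{-K^2}$, with $c$ small. By (a) for $L^{(i)}$, we have $L^*(ab)\le\tau_K(b)L^*(a)$. So the share of the exceptional $a$ in $\sum L^*(a)/a$ is at most
$$\sum_{u,v}\frac{\tau_K(u)^2+\tau_K(v)^2}{2uv}\ll\eta_i\sum_{P^+(u)\le z_i}\frac{\tau_K(u)^2}u\ll\eta_i(\log z_i)^{K^2}.$$
It is therefore at most $\frac12$, and the lower bound follows.
\end{proof}

Call a positive function $f$ of finite subsets of $(0,T]$ \emph{moderate} if $f(\Pi)\le f(\Pi\cup\{\xi\})\le Kf(\Pi)$ always holds. Write $\E_fX=\E[Xf(\Pi)]/\E f(\Pi)$.

\begin{lemma}\label{bias}
Let $f$ be moderate.

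{\rm(a)} If $J$ has bounded measure, then $\E f(\Pi\setminus J)\asymp\E f(\Pi)$.

{\rm(b)} There is a function $\lambda_f$ with values in $[1,K]$ such that $\E_f\sum_{\xi\in\Pi}g(\xi)=\int g\lambda_f$ for bounded $g$. If $g\ge0$, then $\E_f\exp\sum_{\xi\in\Pi}g(\xi)\le\exp(K\int(e^g-1))$.
\end{lemma}

\begin{proof}
For (a) use $f(\Pi)\le K^{N(J)}f(\Pi\setminus J)$ and independence. By Mecke's formula \cite[Chapter 4]{LP}, the $r$-point correlation function under $\E_f$ is $\E f(\Pi\cup\{\xi_1,\dots,\xi_r\})/\E f(\Pi)\in[1,K^r]$. Take $r=1$ for the first part of (b), and expand $\prod_\xi(1+(e^{g(\xi)}-1))$ for the second.
\end{proof}

Put $\Delta(t)=1+\dist(t,\mathcal S)$, so that $\Delta(t')\le\Delta(t)(1+|t-t'|)$. For real $b$, define $\Phi_b$ like $\Phi$, but with $e^{|F|}\prod_i\Delta(t_i)^b$ on the right side of \eqref{LP}. Each $\Phi_b$ is moderate. Indeed, a feasible measure for $\Pi$ remains feasible if we give a new point a fixed colour. Conversely, a feasible measure for $\Pi\cup\{\xi\}$ splits, according to the colour of $\xi$, into at most $K$ feasible measures for $\Pi$.

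For $\xi>0$ let $p(\xi)$ be the least prime $p$ with $\sum_{p'\le p}1/p'\ge\xi$. Then $\log p(\xi)\asymp e^\xi$. To a colouring $\chi$ we attach the box of the integers $a_i(\chi)=\prod_{\chi(\xi)=i}p(\xi)$. Let $L(\Pi)$ be the volume of the union of these boxes. This function is moderate too.

\begin{lemma}\label{stab}
Bounded changes of the $s_i$ and $T_i$ that keep the $s_i$ in order change $\E\Phi$ by a bounded factor. Moreover $S\asymp e^T\,\E L(\Pi)$.
\end{lemma}

\begin{proof}
By Lemma \ref{bias}(a) we may delete the points lying between the old and new value of a parameter. The colourings are then the same for both sets of parameters. Moving each $t_i$ to the nearest point of its new range preserves the classes and changes $|F|$ by $O(1)$. This proves the first claim.

In the same way, for the second claim we may replace each $T_i$ by $\sum_{p\le z_i}1/p$. Then $e^T\E L(\Pi)=\sum_aL(a)/(a\prod_{p^j\|a}j!)$. This lies between $S$ and the part of $S$ with $a$ squarefree. These two are comparable by Lemma \ref{LS}(a), since $\sum\tau_K(b)/b$ converges over squarefull $b$.
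\end{proof}

The following lemma is the main new tool. We prove it in Section \ref{order}.

\begin{lemma}\label{key}
For every real $b$ we have $\E\Phi_b\asymp_b\E\Phi$.
\end{lemma}

\section{Lower bounds}

We first treat intervals that are not extremely short. The numbering of the intervals is irrelevant in the next two lemmas, and in the first one $z_K\ge2$ is a free parameter.

\begin{lemma}\label{reg}
Let $k\ge0$ and $0<\delta\le\frac12$. Suppose that $y_i\ge2$ and $z_i-y_i\ge z_i^\delta$ for $i\le k$, and that $z_K^{1/3}z_1\cdots z_k\le x\le z_Ky_1\cdots y_k$. Then there is a multiset $\mathcal M$ of integers counted by $\HH$, with multiplicities $\ll_\delta1$, such that
$$|\mathcal M|\asymp_\delta\frac{xS}{\log z_1\cdots\log z_K}.$$
For every $q$, the proportion of $\mathcal M$ divisible by $q$ is $\ll_\delta q^{-c}$, where $c=c(k,\delta)>0$.
\end{lemma}

\begin{proof}
Let $\epsilon=\epsilon(k,\delta)$ be small, and let $\mathcal A_0$ consist of the integers with no prime factor in $\bigcup_{i\le K}(z_i^\epsilon,z_i]$. By Lemma \ref{LS}(b), it contributes $\gg_\delta S$ to $S$. Choose $a\in\mathcal A_0$ with probability proportional to $L(a)/a$. Then $q\mid a$ with probability at most $\tau_K(q)/q$, so the logarithm of the $z_i$-smooth part of $a$ has mean $O(\epsilon\log z_i)$. By Markov's inequality, the set $\mathcal A$ of those $a\in\mathcal A_0$ whose $z_i$-smooth part is at most $z_i^{\delta/4}$ for all $i\le K$ still contributes $\gg_\delta S$.

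For each $a\in\mathcal A$ fix a maximal family of admissible factorizations with disjoint boxes. For each of them form all products $n=am_1\cdots m_K$ with $P^-(m_i)>z_i^\epsilon$ and
$$y_i/a_i<m_i\le z_i/a_i\quad(i\le k),\qquad m_K\le X:=x/(am_1\cdots m_k).$$
These products make up $\mathcal M$. Note that $z_K^{1/5}\le X\le z_K$. By Lemma \ref{sieve}, a given $a$ yields $\asymp_\delta xL(a)/(a\prod_i\log z_i)$ products. The integer $n$ determines $a$, and $n/a$ has at most $K/\epsilon$ prime factors. Since $a,m_1,\dots,m_k$ determine the box, the multiplicities are bounded.

The proportion of products with $q\mid a$ is $\ll_\delta\tau_K(q)/q$. If $1<q\mid m_i$, then $z_i^\epsilon<q\le z_i$. For $i\le k$, the sum of $1/m_i$ over the multiples of $q$ in $(y_i/a_i,z_i/a_i]$ is at most
$$\frac{\eta_i}q+\frac1{\max\{q,y_i/a_i\}}\ll\eta_i\big(q^{-1}+z_i^{-\delta/2}\big).$$
For $i=K$ there are at most $X/q$ multiples. In both cases the proportion with $q\mid m_i$ is $\ll_\delta q^{-\delta/2}\log z_i\ll_\delta q^{-\delta/3}$. Finally, if $q\mid n$, then some divisor of $q$ of size at least $q^{1/(K+1)}$ divides one of $a,m_1,\dots,m_K$. The divisor bound completes the proof.
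\end{proof}

\begin{lemma}\label{low}
Under \eqref{hyp} we have $\HH\gg xS/(\log z_1\cdots\log z_K)$.
\end{lemma}

\begin{proof}
Lower each $z_i$, $i\le k$, to $\max\{y_i+1,y_ie^{\eta_i/(2k)}\}$. This changes $\eta_i$ and $\log z_i$ by bounded factors. Now $z_i/y_i\le z_K^{2/(3k)}$, and so $z_K^{1/3}z_1\cdots z_k\le x$.

Put $h_i=z_i-y_i$. Let $\delta_0=\frac12$, and let $\delta_{j+1}>0$ be sufficiently small in terms of $\delta_j$ and $k$. One of the intervals $(\delta_{j+1},\delta_j)$ with $0\le j\le k$ contains none of the numbers $\log h_i/\log z_i$. Call it $(\delta',\delta)$. After renumbering, $h_i\le z_i^{\delta'}$ for $i\le r$, $h_i\ge z_i^\delta$ for $r<i\le k$, and $z_1\le\dots\le z_r$. Apply Lemma \ref{reg} to the indices $i>r$, with $x/(z_1\cdots z_r)$ in place of $x$. Consider the tuples $(m,d_1,\dots,d_r)$ with $m\in\mathcal M$ and $y_j<d_j\le z_j$. Each product $md_1\cdots d_r$ is counted by $\HH$.

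Put $R=2k+4$. Call a tuple \emph{$j$-bad} if $md_1\cdots d_j$ has $R$ distinct divisors in $(y_j,z_j]$. Any two of these have greatest common divisor at most $h_j$, and $y_j\ge z_j^{1/2}$. So their least common multiple $q$ is at least $z_j^{k+2-\delta'R^2}\ge z_j^{k+1}$. Thus $m$ is divisible by $q/(q,d_1\cdots d_j)\ge z_j$. There are at most $(2h_j)^R$ choices for the $R$ divisors, so the proportion of $j$-bad tuples is $\ll_\delta z_j^{\delta'R-c}$. Such tuples exist only if $h_j\ge2$, that is, only if $z_j\ge2^{1/\delta'}$. As $\delta'$ is small in terms of $\delta$, the proportion is at most $1/(2k)$.

Hence at least half of the tuples are not bad for any $j$. An integer arises from $O(1)$ such tuples, as we see by recovering $d_r,\dots,d_1$ in turn. Therefore $\HH\gg|\mathcal M|h_1\cdots h_r$. Since $h_j/z_j\asymp\eta_j$ for $j\le r$, the result follows from $r$ applications of the upper bound in Lemma \ref{LS}(c).
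\end{proof}

\begin{lemma}\label{second}
If all $s_i$ and $T_i$ are integers, then $\E L(\Pi)\gg\E\Phi_{-2}(\Pi)$.
\end{lemma}

\begin{proof}
Fix $\Pi$ and an optimal measure $\mu$ for $\Phi_{-2}(\Pi)$. Replace each point $\xi$ by an independent uniform point $\xi'$ of $(\lceil\xi\rceil-1,\lceil\xi\rceil]$. The new set $\Pi'$ has the same colourings as $\Pi$, and it is Poisson when $\Pi$ is. Let $\mathbb P'$ and $\E'$ refer to this resampling. By the Brun--Titchmarsh inequality, if $J$ is an interval of length $O(\eta)$ and $u=\lceil\xi\rceil$, then
\begin{equation}\label{anti}
\mathbb P'(\log p(\xi')\in J)\ll\min\{1,\eta e^{-u}\}+\exp(-ce^u)
\end{equation}
for an absolute $c>0$. (Enlarge $J$ to length $\exp(-ce^u)$ if it is shorter.)

Let $P(\chi,\chi')$ be the probability that the boxes of two colourings of $\Pi'$ meet. To bound it, start with the partition of $\{1,\dots,K\}$ into singletons, and run through $\Pi$ in decreasing order. Whenever $\chi(\xi)$ and $\chi'(\xi)$ lie in different blocks, merge the two blocks. If $i$ is the smaller of their two maxima, put $\xi_i=\xi$, and let $D_i$ be the block that contained $i$ just before the merger. If $i\le k$ is still the maximum of a block at the end, let $D_i$ be that block and leave $\xi_i$ undefined. The sets $D_i$ are nested or disjoint, and $\max D_i=i$.

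If the boxes meet, then $|\sum_{j\in D_i}\log(a_j(\chi)/a_j(\chi'))|\le k\eta_i$ for each $i$. When $\xi_i$ is defined, this sum equals $\pm\log p(\xi_i')$ plus terms coming from points below $\xi_i$. Exposing the points in increasing order, we see that $P(\chi,\chi')$ is at most the product of the bounds \eqref{anti} with $\eta=\eta_i$ and $u=u_i:=\lceil\xi_i\rceil$.

Let $u$ be the largest $u_i$ for which the second term of \eqref{anti} dominates, with $u=0$ if there is none. Put $t_i=\max\{s_i,u_i\}$ if $u_i$ is defined and exceeds $u$, and $t_i=s_i$ otherwise. This defines a frame $F$ with integer times, and
$$P(\chi,\chi')\ll\exp(-ce^u)\,Ve^{-|F|},\qquad V:=\eta_1\cdots\eta_k.$$
For every $\xi>u$, the colours $\chi(\xi)$ and $\chi'(\xi)$ lie in the same block of $\pi_F(\xi)$. So, given $\chi$, $F$ and $u$, the possible $\chi'$ lie in at most $K^{N(0,u]}$ classes of $F$. Since $\sum_{t\in\mathbb Z}\Delta(t)^{-2}\ll1$, we obtain
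$$\sum_{\chi'}\mu(\chi')P(\chi,\chi')\ll VY,\qquad Y:=\sum_{u\ge0}K^{N(0,u]}\exp(-ce^u).$$
Let $g$ be the sum of the indicators of the boxes, weighted by $\mu$. Then $\int g=V|\mu|$ and $\E'\int g^2\ll V^2Y|\mu|$. By the Cauchy--Schwarz inequality, $\E'L(\Pi')\gg\Phi_{-2}(\Pi)/Y$.

Take $f=\Phi_{-2}$ in Lemma \ref{bias}(b). By Markov's inequality, with $\E_f$-probability at least $\frac12$ we have $N(0,u]\le4Ku^3$ for all integers $u\ge1$. In that case $Y\ll1$, and the lemma follows.
\end{proof}

\section{Upper bounds}

\begin{lemma}\label{up}
Under \eqref{hyp} we have $\HH\ll xS/(\log z_1\cdots\log z_K)$.
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=0$ we have $z_1=x$ and $S\asymp\log x$, so the claim holds.

Suppose first that $\eta_i\ge\frac1{2k}\min\{\log z_i,\log z_K\}$ for some $i\le k$. Drop the condition on $d_i$. The bound for the cofactor becomes $y_iz_K$, and $\log(y_iz_K)\asymp\log z^*$, where $z^*=\max\{z_i,z_K\}$. Let $S^*$ be $S^{(i)}$ with $z^*$ in place of $z_K$. We can assign a $z^*$-smooth cofactor either to $a_i$ or to $a_K$, so $S\ge\eta_iS^*$. Thus $S/(\log z_i\log z_K)\gg S^*/\log z^*$, and the induction hypothesis applies.

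We may now assume that $y_i\ge z_i^{1/2}$ and $z_i/y_i\le z_K^{1/(2k)}$ for all $i\le k$. Call $d\in(y_i,z_i]$ \emph{$i$-bad} if $\sum_{q\mid d,\,q>\eta_i^{-2}}\Lambda(q)<\frac12\log d$. We claim that
\begin{equation}\label{bad}
\sum_{d\ i\text{-bad}}\frac1d\ll\min\{\eta_i,(\log z_i)^{-K^2}\}.
\end{equation}
This is clear if the minimum is $\eta_i$, because $z_i\ge y_i+1$. Otherwise a bad $d$ has a divisor greater than $z_i^{1/4}$ with no prime factor above $(\log z_i)^{2K^2}$. Rankin's trick with exponent $\sigma=1/(4K^2)$ then bounds the sum by $z_i^{-\sigma/4}\exp(O(\sqrt{\log z_i}))$, which proves \eqref{bad}.

For a fixed value $d_i=d$, the induction hypothesis applies to $n/d\le x/d$, with a cofactor bound in $[z_K^{1-1/(2k)},z_K]$. It leaves $\ll(x/d)S^{(i)}/\prod_{j\ne i}\log z_j$ possibilities for $n$. By \eqref{bad} and Lemma \ref{LS}(c), the integers with a bad $d_i$ make an acceptable contribution.

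Any other $n$ can be written as $d_1\cdots d_K$ with no $d_i$ bad, $i\le k$. Since $\log(x/n)+\log d_K\ge\frac12\log z_K$, we have
$$\prod_{i\le K}\log z_i\ll\Big(\frac xn+\sum_{q\mid d_K}\Lambda(q)\Big)\prod_{i\le k}\ \sum_{q_i\mid d_i,\ q_i>\eta_i^{-2}}\Lambda(q_i).$$
Expand the right side and write $n=aq_1\cdots q_kq$, with $q=1$ for the term $x/n$. The point $(\log(y_i/q_i))_{i\le k}$ lies in the box of an admissible factorization of $a$. Summing over $q$ by Chebyshev's bound, we find that the number of such $n$ is
$$\ll\frac x{\log z_1\cdots\log z_K}\sum_a\frac1a\sum_{q_1,\dots,q_k}\prod_{i\le k}\frac{\Lambda(q_i)}{q_i},$$
where the $q_i>\eta_i^{-2}$ are subject to this condition. The sum of $\Lambda(q)/q$ over $q>\eta^{-2}$, with $\log q$ in an interval of length $3\eta$, is $O(\eta)$. For $\eta>1$ this is Mertens's estimate. For $\eta\le1$ it follows from the Brun--Titchmarsh inequality, the higher prime powers contributing $O(\eta)$ in all. Covering the union of the boxes by threefold dilates of disjoint ones, we conclude that the inner sum is $O(L(a))$.
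\end{proof}

\begin{lemma}\label{cover}
We have $\E L(\Pi)\ll\E\Phi_2(\Pi)$.
\end{lemma}

\begin{proof}
Split the union of the boxes into disjoint measurable pieces, one inside the box of each colouring $\chi$. Let $\mu(\chi)$ be the volume of that piece, so that $|\mu|=L(\Pi)$. On the union of the boxes of an $F$-class, the linear form $\sum_{j\in D_i}v_j$ is confined to an interval of length
$$k\eta_i+\sum_{\xi\le t_i}\log p(\xi)\ll e^{t_i}\Delta(t_i)^2X,\qquad X:=1+\sum_{\xi\in\Pi}\Delta(\xi)^{-2}.$$
Here we used that $e^{\xi-t}\ll\Delta(t)^2/\Delta(\xi)^2$ for $\xi\le t$. These $k$ forms make a triangular system of determinant $1$, so $L(\Pi)\ll X^k\Phi_2(\Pi)$. By Lemma \ref{bias}(b) with $f=\Phi_2$, we have $\E_fX^k\ll1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
By Lemmas \ref{low} and \ref{up} it suffices to show that $S\asymp e^T\E\Phi$, since $e^T\asymp\log x$. By Lemmas \ref{LS}(b) and \ref{stab} we may round the $s_i$ and $T_i$ up to integers. Now combine Lemmas \ref{stab}, \ref{key}, \ref{second} and \ref{cover}.
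\end{proof}

\section{Estimates from order statistics}\label{order}

Let $P_r(u,v)$ be the probability that the order statistics of $r\ge1$ independent uniform points of $[0,1]$ satisfy $\xi_i\ge(i-u)/v$ for all $i$. Parts (a) and (b) of the next lemma are results of Ford, in the form given in \cite[Lemma 5.1]{K1}. Part (c) is Daniels's formula \cite{Da}.

\begin{lemma}\label{os}
{\rm(a)} If $u\ge0$ and $w=u+v-r>0$, then $P_r(u,v)\ll(u+1)(w+1)/r$.

{\rm(b)} If $1\le u\le r$, then $P_r(u,r+1-u)\ge(u-\frac12)/(r+\frac12)$.

{\rm(c)} If $v\ge r$, then $P_r(0,v)=1-r/v$.
\end{lemma}

Let $I=(a,a']\subset(0,T]$ lie in a gap. For a frame $F$ and $\theta\in(a,a')$, define a frame $F_\theta$ by moving each $t_i\in(a,a')$ to $a$ if $t_i<\theta$, and to $a'$ otherwise. Then
\begin{equation}\label{avg}
\frac1{|I|}\int_I|F_\theta|\,d\theta=|F|,\qquad\pi_{F_\theta}(t)=\begin{cases}\pi_F(\theta)&(t\in I),\\\pi_F(t)&(t\notin I).\end{cases}
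\end{equation}
The usual bound for multinomial coefficients shows that the colourings of type $\bv n$ of a subset of $I$ lie in at most $\exp\Ent(\bv n,\pi_F(\theta))$ classes of $F_\theta$. The next lemma goes in the opposite direction.

\begin{lemma}\label{spread}
Take $N$ independent uniform points of $I$, and a possible type $\bv n$ for their colourings. There is a measure $\nu$ on these colourings, depending on the points, such that $\E|\nu|\ge(N+2)^{-O(1)}$ and every class of every frame $F$ has mass at most
$$\exp\Big(-\frac1{|I|}\int_I\Ent(\bv n,\pi_F(t))\,dt\Big).$$
\end{lemma}

\begin{proof}
We may assume $N\ge1$. Colour the points independently, giving colour $j$ probability $n_j/N$. Keep the colourings of type $\bv n$ in which, for all $j$ and $l$, the $l$th smallest point of colour $j$ is at least $a+(l-1)|I|/n_j$. By Lemma \ref{os}(b) with $u=1$, this happens with probability at least $(N+1)^{-K}\prod_j(2n_j+1)^{-1}$.

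For $n_j\ge1$ put $g_j(t)=\log(N/n_B)$, where $B$ is the block of $\pi_F(t)$ containing $j$. This function is non-decreasing and takes values in $[0,\log N]$. The class of $\chi$ has probability $\exp(-\sum_\xi g_{\chi(\xi)}(\xi))$. If $\chi$ is kept, then
$$\sum_{\chi(\xi)=j}g_j(\xi)\ge\sum_{l=0}^{n_j-1}g_j\Big(a+\frac{l|I|}{n_j}\Big)\ge\frac{n_j}{|I|}\int_Ig_j-\log N.$$
Since $\sum_jn_jg_j(t)=\Ent(\bv n,\pi_F(t))$, we may take for $\nu$ the kept part of the measure, divided by $N^K$.
\end{proof}

\begin{lemma}\label{haar}
Let $b\ge0$, $f=\Phi_b$ and $|I|\ge1$. The averages of $\lambda_f$ over the two halves of $I$ differ by $O_b(|I|^{-1/3})$.
\end{lemma}

\begin{proof}
Condition on $\Pi\setminus I$ and on $N=N(I)$. Let $\Phi^*$ be the value of $\Phi_b$ for an arbitrary position of the $N$ points in $I$. Restrict an optimal measure for $\Phi^*$ to the type $\bv n$ on $I$ that carries most mass, and let $\mu'$ be its marginal on $\Pi\setminus I$. Then $|\mu'|\ge(N+1)^{-K}\Phi^*$. For an $F$-class $\mathcal C$ of colourings of $\Pi\setminus I$, the constraints for $F_\theta$ give
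$$\mu'(\mathcal C)\le\exp\big(\Ent(\bv n,\pi_F(\theta))+|F_\theta|\big)(1+|I|)^{kb}\prod_i\Delta(t_i)^b.$$
Take the geometric mean over $\theta$ and use \eqref{avg}. It follows that, for any position of the $N$ points, the measure $(1+|I|)^{-kb}\mu'\otimes\nu$ is feasible for $\Phi_b$, where $\nu$ comes from Lemma \ref{spread}. So the conditional mean of $\Phi_b$ is at least $\Phi^*/D$, with $D=(N+|I|+2)^{O_b(1)}$.

Consequently, under $\E_f$ the conditional law of the $N$ points has density at most $D$ with respect to the uniform law. Let $W$ be the difference between the numbers of points in the two halves. Under the uniform law $W$ is a sum of $N$ independent signs, and $\E\exp(W^2/(4N))\le2$ if $N\ge1$. By Jensen's inequality, the conditional $\E_f$-mean of $|W|$ is $\ll\sqrt{N\log(2D)}\ll_b(N+|I|)^{2/3}$. Since $\E_fN\le K|I|$, we get $\E_f|W|\ll_b|I|^{2/3}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
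By monotonicity it suffices to prove that $\E\Phi_{-b}\gg_b\E\Phi_b$ for $b\ge0$. Put $A=2b+1$. On a gap of length $\ell$, define
$$h(t)=A\sum_{r\in\mathcal R}\min\Big\{1,\frac{\dist(t,\mathcal S)}r\Big\},\qquad\mathcal R=\{\ell/2,\ell/4,\dots\}\cap[4A,\infty).$$
Then $h$ vanishes on $\mathcal S$, $|h'|\le\frac12$, $\int h'^2\ll_b1$ and $e^{h(t)}\gg_b\Delta(t)^{2b}$. The map $\psi(t)=t+h(t)$ is an increasing bijection of each gap, and $\Delta(\psi(t))\asymp\Delta(t)$. A frame with times $t_i$ has the same classes on $\psi^{-1}\Pi$ as the frame with times $\psi(t_i)$ has on $\Pi$. Hence
$$\Phi_{-b}(\Pi)\gg_b\Phi_b(\psi^{-1}\Pi).$$
The process $\psi^{-1}\Pi$ is Poisson with intensity $\psi'$, and $\int_0^T\psi'=T$. So, with $f=\Phi_b$, Jensen's inequality gives
$$\frac{\E\Phi_b(\psi^{-1}\Pi)}{\E\Phi_b(\Pi)}=\E_f\prod_{\xi\in\Pi}\psi'(\xi)\ge\exp\int_0^T\lambda_f\log(1+h')\gg_b\exp\int_0^T\lambda_fh'.$$
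On a gap inside $[0,T]$, the last integral equals $A\sum_{r\in\mathcal R}(\lambda^-_r-\lambda^+_r)$, where $\lambda^-_r$ and $\lambda^+_r$ are the averages of $\lambda_f$ over the initial and final segments of length $r$. By Lemma \ref{haar} and telescoping, both differ by $O_b(r^{-1/3})$ from the average over the whole gap. So the integral is $O_b(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Write $\Po(\ell,n)=e^{-\ell}\ell^n/n!$. By Stirling's formula,
\begin{equation}\label{stir}
\Po(\ell,n)\asymp(n+1)^{-1/2}e^{-\ell Q(n/\ell)}.
\end{equation}
By Lemma \ref{bias}(b) and Markov's inequality, sets with $|\Pi|\le2KT$ give at least half of $\E\Phi$. Split the colourings of these sets according to their types $\bv n_I$ on the gaps $I$. There are $(T+2)^{O(1)}$ possibilities, and each defines a profile $\bv\lambda=\bv n_I/|I|$. For a frame with times in $\mathcal S$, the colourings with these types lie in at most $\exp\int\Ent(\bv\lambda,\pi_F)$ classes. Together with \eqref{LP} and \eqref{stir}, this proves the upper bound.

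For the lower bound take an optimal profile $\bv\lambda$. Comparison with the zero profile gives $\int(\lambda\log K-Q(\lambda))\ge-T$, so $\int\lambda\ll T$. Round each vector $|I|\bv\lambda$ down to an integer vector $\bv n_I$. This lowers the expression in braces by at most $O(\log(T+2))$. By \eqref{avg}, applied in each gap, the minimum of $|F|+\int\Ent(\bv\lambda,\pi_F)$ over all frames is attained at a frame with times in $\mathcal S$; negative times may be replaced by $s_i$. Let $M'$ be this minimum for the rounded profile. Condition on $N(I)=n_I$ for all $I$, and take the measures $\nu_I$ of Lemma \ref{spread}. Then $e^{M'}\bigotimes_I\nu_I$ satisfies \eqref{LP}, and \eqref{stir} completes the proof.
\end{proof}

We also need a ballot estimate. Let $1\le m\le k$, $\ell\ge1$ and $\sigma\ge0$, and put
$$Z(t)=N(t,\ell]\log(m+1)-m(\ell-t)\quad(0\le t\le\ell),\qquad\lambda=\frac{m+\sigma/\ell}{\log(m+1)}=(m+1)^\alpha.$$

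\begin{lemma}\label{ballot}
Suppose that $\alpha\le1$, and put $Z^*=\min\{\min_tZ(t),Z(0)-\sigma\}$.

{\rm(a)} If $0\le\theta<\alpha<\theta'\le1$, with both differences bounded away from $0$, then
$$\E\exp\big(\theta(Z(0)-\sigma)+(\theta'-\theta)Z^*\big)\ll(1+\sigma)\ell^{-3/2}e^{-Q(\lambda)\ell}.$$

{\rm(b)} The event that $N(0,\ell]=\lceil\lambda\ell\rceil$ and $\min_t Z(t)\ge-\log(m+1)$ has probability $\gg(1+\sigma)\ell^{-3/2}e^{-Q(\lambda)\ell}$.
\end{lemma}

\begin{proof}
Put $v=m\ell/\log(m+1)$. Given that there are $r\ge v-g$ points, the event $\min Z\ge-g\log(m+1)$ has probability $P_r(r-v+g,v)$. So (b) follows from Lemma \ref{os}(b) and \eqref{stir}.

For (a), split according to an integer $g\ge1$ with $-g\le Z^*/\log(m+1)\le1-g$. Then $j:=r-\lambda\ell+g\ge0$. We have $\Po(\ell,r)/(r+1)\ll\ell^{-3/2}e^{-Q(\lambda)\ell}\lambda^{g-j}$. By Lemma \ref{os}(a), the expectation is
$$\ll\ell^{-3/2}e^{-Q(\lambda)\ell}\sum_{g,j}(j+\sigma+1)(g+1)(m+1)^{-(\alpha-\theta)j-(\theta'-\alpha)g},$$
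and the sum is $O(1+\sigma)$.
\end{proof}

\section{Boxes with comparable endpoints}

Assume \eqref{comp}, and let the constants depend also on $\delta$ and $\epsilon$. Points above $\log\log y$ must have colour $K$ and do not affect $\Phi$. Also $\log x\asymp\log z_K$. By Theorem \ref{th1} and Lemma \ref{stab},
$$\HH\asymp x\Psi,\qquad\Psi:=e^{-kT}\E\Phi,$$
where from now on $T_1=\dots=T_K=T=\log\log y$. For a frame $F$ put $r(t)=|\{i:t_i<t\}|$, and put $m(t)=|\{i\le k:s_i<t\}|$.

\begin{lemma}\label{unif}
There is $c=c(k)>0$ such that $\Psi\gg\E\exp\inf_F\Gamma(F)$, where
$$\Gamma(F)=\sum_{\xi\in\Pi,\ m(\xi)>0}\Big(\frac{r(\xi)}{m(\xi)}\log(m(\xi)+1)+c\,\mathbf 1_{0<r(\xi)<m(\xi)}\Big)-\sum_{i\le k}(T-t_i).$$
\end{lemma}

\begin{proof}
Fix $\Pi$. Give the points $\xi$ independent uniform colours from $\{1,\dots,m(\xi)\}\cup\{K\}$, and call the resulting law $\nu$. The partition $\pi_F(\xi)$ splits these $m+1$ colours into $r+1$ blocks. Let $\iota_\xi=\log((m+1)/n)$, where $n$ is the size of the block containing $\chi(\xi)$. The class of $\chi$ has measure $\exp(-\sum\iota_\xi)$.

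Let $\gamma_\xi$ be the term of $\xi$ in $\Gamma(F)$, with $\gamma_\xi=0$ if $m=0$. If $r\in\{0,m\}$, then $\iota_\xi=\gamma_\xi$. If $0<r<m$, the strict convexity of $u\log u$ shows that the mean of $\iota_\xi$ is at least
$$\log(m+1)-\frac{(m+1-r)\log(m+1-r)}{m+1}>\frac rm\log(m+1).$$
Hence $\exp(c(\gamma_\xi-\iota_\xi))$ has mean at most $1$ if $c$ is small. Put $b=2/c$. By Markov's inequality, the $\chi$ whose class has measure greater than $A\prod_i\Delta(t_i)^b\exp(-\sum\gamma_\xi)$ have total measure at most $A^{-c}\prod_i\Delta(t_i)^{-2}$. Discard them, for every frame with times in $\mathcal S\cup\mathbb Z$. If $A$ is a large constant, at least half of $\nu$ remains. An arbitrary frame is handled by rounding its times up to $\mathcal S\cup\mathbb Z$, which only enlarges the classes. Rescaling what remains of $\nu$, we get $e^{-kT}\Phi_b\gg\exp\inf_F\Gamma(F)$. Now apply Lemma \ref{key}.
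\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
By Lemma \ref{stab} we may assume $s_1\ge0$. Put $s_K=T$, $\ell_m=s_{m+1}-s_m=\log(1/u_m)$ and
$$Z_m(t)=N(t,s_{m+1}]\log(m+1)-m(s_{m+1}-t)\qquad(s_m\le t\le s_{m+1}).$$
These processes are independent. Let $t_{i,m}$ be the point of $[s_m,s_{m+1}]$ nearest to $t_i$. Then
$$\Gamma(F)\ge\sum_{m\le k}\frac1m\sum_{i\le m}Z_m(t_{i,m})\ge\sum_{m\le k}\min Z_m.$$
So the lower bound follows from Lemmas \ref{unif} and \ref{ballot}(b) with $\sigma=0$. Here and below, a factor with $\ell_m<1$ is trivially $\asymp1$.

For the upper bound, count the classes of the frames with $D_i=\{i\}$ and $t_i=\max\{s_i,t\}$. For each $m$ this gives
$$\log(e^{-kT}\Phi)\le\min Z_m+\sum_{j>m}Z_j(s_j).$$
Define $\alpha^*_m$ by $(m+1)^{\alpha^*_m}=m/\log(m+1)$. Thus $\alpha_m^*=v^{-1}\log\int_0^1e^{vt}dt$ with $v=\log(m+1)$, and by convexity these numbers increase strictly and lie in $(0,1)$. Choose
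$$0=\theta_1<\alpha_1^*<\theta_2<\dots<\theta_k<\alpha_k^*<\theta_K=1,$$
and average the $k$ inequalities with weights $\theta_{m+1}-\theta_m$. We obtain
$$\Psi\le\prod_{m\le k}\E\exp\big(\theta_mZ_m(s_m)+(\theta_{m+1}-\theta_m)\min Z_m\big),$$
and Lemma \ref{ballot}(a) completes the proof.
\end{proof}

We turn to Theorem \ref{th4}. Put $b_i=1+\beta_i$, so that $T-s_i=b_iT$ and $b_1\ge\dots\ge b_k\ge1$. If $T$ is bounded, both sides of the theorem are $\asymp x\eta_1\cdots\eta_k$, because $G=\sum b_i+O(1)$. So let $T$ be large. Define
$$q_i=(w_{i+1}/w_i)^{1/\alpha_i},\qquad\Lambda_1=w_1,\qquad\Lambda_{i+1}=q_i\Lambda_i,\qquad\lambda_i=\Lambda_i-\Lambda_{i+1},\qquad\lambda_K=\Lambda_K.$$
The function $e(u,v)=(u+v)\log(u+v)-u\log u-v\log v$ is strictly increasing in both variables. Put $e_i=e(\lambda_i,\Lambda_{i+1})$ and $\kappa_i=\sum_{j=i}^k(b_j-e_j)$, with $\kappa_K=0$. A direct calculation gives
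\begin{equation}\label{calc}
\frac{\partial w_1}{\partial\alpha_i}=e_i,\qquad\Lambda_i\log w_i=\alpha_ie_i+\Lambda_{i+1}\log w_{i+1}.
\end{equation}

\begin{lemma}\label{kkt}
{\rm(a)} We have $\lambda_1\ge\dots\ge\lambda_k=\lambda_K\gg1$, with $\lambda_i=\lambda_{i+1}$ if $\alpha_i=\alpha_{i+1}$. Also $\lambda_i\le\Lambda_{i+1}$ for $i\le k$, and $e_{i-1}-e_i\gg1$ for $2\le i\le k$.

{\rm(b)} At a maximum in \eqref{G} we have $\kappa_i\ge0$ and $(\alpha_{i-1}-\alpha_i)\kappa_i=0$ for all $i\le k$.

{\rm(c)} If {\rm(b)} holds and $\kappa_i=0$, where $2\le i\le k$, then $b_{i-1}-b_i\ge e_{i-1}-e_i$.
\end{lemma}

\begin{proof}
Part (a) follows from $\lambda_i=\Lambda_iw_i^{-1/\alpha_i}=\Lambda_{i+1}w_{i+1}^{-1/\alpha_i}$ and compactness.

Raising $\alpha_i,\dots,\alpha_k$ together changes the expression in \eqref{G} at rate $\kappa_i$. This is allowed when $\alpha_{i-1}>\alpha_i$, and lowering them is allowed when $\alpha_k>\frac12$. So (b) holds once we exclude $\alpha_k=\frac12$. In that case let $i$ be least with $\alpha_i=\frac12$, and put $n=K+1-i\ge2$. As $q_j\le w_{j+1}/w_j$, we have $\Lambda_i\le w_i=\sqrt n$. Hence $\kappa_i\ge n-1-\Lambda_i\log n>0$, contradicting maximality.

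For (c), note that $\kappa_{i-1}\ge0$ gives $b_{i-1}\ge e_{i-1}$, and $\kappa_{i+1}\ge0$ gives $b_i\le e_i$.
\end{proof}

\begin{rk}\label{rk}
The function $w_1$ is convex in $\bv\alpha$, because $\alpha\log(1+e^{v/\alpha})$ is convex in $(\alpha,v)$ and increasing in $v$. Let $k=2$, take any $1>\alpha_1>\alpha_2$ close to $1$, and put $b_i=e_i$; note that $e_2$ is close to $\log4>1$. Then $\bv\alpha$ attains the maximum in \eqref{G}, and the exponent of $\log\log y$ in Theorem \ref{th4} is $-(1+\alpha_1)/2$.
\end{rk}

\begin{proof}[Proof of Theorem \ref{th4} in case {\rm(ii)}]
Put $\sigma=T\sum\beta_i$, and use the notation of Lemma \ref{ballot} with $m=k$ and $\ell=T$. If $\epsilon_k$ is small, then $\alpha$ is bounded away from $0$ and $1$. By Lemma \ref{kkt} all the $\alpha_i$ are equal. Hence they equal $\alpha$, and $G=Q(\lambda)$. We must therefore show that $\Psi\asymp(1+\sigma)T^{-3/2}e^{-Q(\lambda)T}$.

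Take the frames with $D_i=\{i\}$ and either all $t_i=t$ or all $t_i=s_i$. They give $e^{-kT}\Phi\le e^{Z^*}$, and the upper bound follows from Lemma \ref{ballot}(a) with $\theta=0$, $\theta'=1$.

For the lower bound, condition on $|\Pi|=\lceil\lambda T\rceil$, so that $Z(0)\ge\sigma$. Consider the two events
$$\min Z\ge-\log K\qquad\text{and}\qquad(\log K-c)N(0,t]\le kt\quad(0\le t\le T),$$
with $c$ as in Lemma \ref{unif}. By Lemma \ref{os}(c) the second has probability $\gg1$ if $\epsilon_k$ is small. Both are increasing in the positions of the points, so they are positively correlated by Harris's inequality. Writing $t^\pm=\max\{\pm t,0\}$, we have
$$\Gamma(F)=\frac1k\sum_iZ(t_i^+)-\sum_it_i^-+cN(\min t_i,\max t_i].$$
Suppose both events hold. If all $t_i\ge0$, then $\Gamma(F)\ge-\log K$. Otherwise we use $Z(t)\ge\sigma-cN(0,t]$ and $\sum t_i^-\le\sigma$ to get $\Gamma(F)\ge0$. Lemmas \ref{unif} and \ref{ballot}(b) complete the proof.
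\end{proof}

In case (i) the uniform colouring need not be optimal, and we use the proportions $\lambda_j$ instead. For non-empty $C\subset\{1,\dots,K\}$ put $C'=C\setminus\{\max C\}$ and
$$d(C)=\sum_{i\in C'}b_i-\sum_{i\in C}\lambda_i\log(\lambda_C/\lambda_i)=\sum_{i\in C'}\big(b_i-e(\lambda_i,\lambda_{C\cap(i,K]})\big).$$
So $d(C)=0$ for singletons, and $d(C)=\kappa_i$ for the \emph{final segment} $C=\{i,\dots,K\}$.

\begin{lemma}\label{gap}
If $|C|\ge2$ and $C$ is not a final segment, then $d(C)\gg1$.
\end{lemma}

\begin{proof}
The pairs $(\bv\alpha,\bv b)$ with $\infty\ge b_1\ge\dots\ge b_k\ge1$ that satisfy Lemma \ref{kkt}(b) form a compact set. So it suffices to show that $d(C)>0$ on this set.

Split $\{1,\dots,k\}$ into maximal runs on which $\alpha_i$ is constant. Consider a run with last element $v$, so that $\kappa_{v+1}=0$. Suppose that it meets $C'$ in $i_1>\dots>i_r$, and put $u=v-r+1$. The set $C\cap(i_j,K]$ consists of $i_1,\dots,i_{j-1}$, together with either a subset of $(v,K]$ or one more element of the run. By Lemma \ref{kkt}(a), its $\lambda$-weight is at most $(j-1)\lambda_v+\Lambda_{v+1}=\Lambda_{v-j+2}$. Therefore
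$$\sum_{j\le r}e(\lambda_{i_j},\lambda_{C\cap(i_j,K]})\le\sum_{i=u}^ve_i=\sum_{i=u}^vb_i-\kappa_u\le\sum_{j\le r}b_{i_j}.$$
Summing over the runs gives $d(C)\ge0$. If $d(C)=0$, then equality holds throughout for the run containing $\min C$. Thus $\kappa_u=0$ and $b_{\min C}=b_u$, and Lemma \ref{kkt}(c) forces $\min C=u$. So $C'\supset[u,v]$ and $\max C>v$. Equality in the first inequality now forces $C\supset(v,K]$, so $C$ is a final segment.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th4} in case {\rm(i)}]
Put $P_i=(1+(\alpha_{i-1}-\alpha_i)\sqrt T)^{-1}$ and $R=e^{-GT}\prod_{i\le k}P_i^{\alpha_{i-1}}$. We must show that $\Psi\asymp R$. For $i\le k$ define $X_i(n)$ by
$$X_i(n)^{\alpha_i}=w_i^n\exp\Big(-T\sum_{j=i}^k\alpha_jb_j\Big)\prod_{j=i+1}^kP_j^{\alpha_{j-1}},$$
and set $X_K=P_K=1$, $\alpha_K=\alpha_k$. Let $\Bi_i(n,m)=\binom nmq_i^m(1-q_i)^{n-m}$. The definitions give
\begin{align}
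e^{-b_iT}\binom nmX_{i+1}(m)^{\alpha_{i+1}/\alpha_i}&=P_{i+1}^{-1}X_i(n)\Bi_i(n,m),\label{id1}\\
\Po(T,n)X_1(n)^{\alpha_1}&=P_1^{-1}R\,\Po(w_1T,n).\label{id2}
\end{align}
For $0\le m\le k$ let $F_m$ be the frame with $D_i=\{i\}$, $t_i=s_i$ for $i\le m$ and $t_i=T$ for $i>m$. An $F_m$-class specifies which points have the colours $1,\dots,m$, and $|F_m|=(k-b_1-\dots-b_m)T$.

\emph{Upper bound.} Let $\mu$ satisfy \eqref{LP}. By downward induction on $i$, an $F_{i-1}$-class with $n$ points of colour at least $i$ has mass at most $e^{|F_{i-1}|}\phi_i(n)$, where
$$\phi_K=1,\qquad\phi_i(n)=\min\Big\{1,e^{-b_iT}\sum_m\binom nm\phi_{i+1}(m)\Big\}.$$
So $\Psi\le\sum_n\Po(T,n)\phi_1(n)$. Put $\omega(n)=1+T/(n+1)$. We claim that
\begin{equation}\label{phi}
\phi_i(n)\ll\omega(n)^{k-i}\min\{1,X_i(n)\}\qquad(1\le i\le k).
\end{equation}
This is an equality for $i=k$. Put $g_i=\min\{1,X_i\}X_i^{-\alpha_i/\alpha_{i-1}}\le1$. Since $X_i$ is a geometric progression with ratio at least $2$, we have $\sum_mg_i(m)\ll1/(\alpha_{i-1}-\alpha_i)$. Hence the mean of $g_i$ is $\ll P_i\,\omega(n)$ under any distribution whose point masses are $\ll(n+1)^{-1/2}$. Moreover, for $0\le j\le k$,
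$$\omega(m)^j\Bi_i(n,m)\ll\omega(n)^j\Bi_i(n+j,m+j).$$
With \eqref{id1}, these facts carry \eqref{phi} from $i+1$ to $i$. Finally, $\omega(n)^k\Po(w_1T,n)\ll\Po(w_1T,n)+\Po(w_1T,n+k)$, and $g_1$ has mean $\ll P_1$ under both of these distributions. So \eqref{id2} and \eqref{phi} give $\Psi\ll R$.

\emph{Lower bound.} By \eqref{calc}, Lemma \ref{kkt}(b) and partial summation,
$$\log X_i(\Lambda_iT)=-\kappa_iT+O(\log T).$$
So for each $i\le K$ there is a set $J_i$ of $\lceil P_i\sqrt T\rceil$ consecutive integers, all equal to $\Lambda_iT+O(\sqrt T)$, on which $X_i\le1$ and $X_i^{1-\alpha_i/\alpha_{i-1}}\asymp1$. Indeed, if $\alpha_{i-1}>\alpha_i$, then $\kappa_i=0$, and we take the integers just below the solution of $X_i=1$. Otherwise we take those just below $\Lambda_iT-C\log T$, with $C$ large. By \eqref{id1}, \eqref{id2} and Stirling's formula,
\begin{equation}\label{win}
e^{-b_iT}|J_{i+1}|\binom nmX_{i+1}(m)\asymp X_i(n)\quad(n\in J_i,\ m\in J_{i+1}),\qquad\sum_{n\in J_1}\Po(T,n)X_1(n)\asymp R.
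\end{equation}

Condition on $|\Pi|=n_1\in J_1$. Choose $n_i\in J_i$ uniformly and independently for $i\ge2$. Then choose uniformly a colouring that has, for each $i$, exactly $n_i$ points of colour at least $i$. Call the resulting law $\nu$. Fix a small $\zeta>0$. Say that $\chi$ is \emph{good} if, for all $j$ and $t$, the number of points of colour $j$ in $(t,T]$ differs from $\lambda_j(T-t)$ by at most $\zeta(T-t)+C_\zeta$. By Chernoff's bound, the good colourings have expected measure at least $\frac12$ if $C_\zeta$ is large. By \eqref{win}, it remains to prove that
\begin{equation}\label{goal}
X_1(n_1)\,\nu(\mathcal C)\ll e^{|F|-kT}
\end{equation}
whenever $\mathcal C$ is the $F$-class of a good colouring. Indeed, a constant multiple of $e^{kT}X_1(n_1)\nu$, restricted to the good colourings, then satisfies \eqref{LP}.

We may assume that each $t_i$ is either $s_i$ or non-negative. Put $A=\{i:t_i=s_i\}$ and $B(t)=\{i:t_i<t\}$. For $0<t\le T$ we have $A\subset B(t)$, and the maxima of the blocks of $\pi_F(t)$ form the set $B(t)\cup\{K\}$. With $\bv\lambda=(\lambda_1,\dots,\lambda_K)$, it follows that
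\begin{equation}\label{z}
z(t):=\Ent(\bv\lambda,\pi_F(t))-|B(t)|-\sum_{i\in A}\beta_i+\kappa_1=\sum_{C\in\pi_F(t)}d(C)+\sum_{i\in B(t)\setminus A}\beta_i.
\end{equation}
If $B(t)=A=\{1,\dots,m\}$ for some $m\ge0$, then $z(t)=\kappa_{m+1}\ge0$. In every other case $z(t)\ge c_0$ for some $c_0=c_0(k,\epsilon)>0$, by Lemma \ref{gap} and the hypothesis $\beta_k\ge\epsilon$.

Suppose first that $\int_0^Tz\ge c_0T/10$. The law $\nu$ is at most $T^{O(1)}$ times the law of independent colours with probabilities $\lambda_j/\Lambda_1$. Since $\mathcal C$ contains a good colouring,
$$\nu(\mathcal C)\le\exp\Big(-\int_0^T\Ent(\bv\lambda,\pi_F(t))\,dt+O(\zeta T)\Big).$$
Also $\log X_1(n_1)=-\kappa_1T+O(\sqrt T)$ and $kT-|F|=\int_0^T|B(t)|\,dt+T\sum_{i\in A}\beta_i$. So the ratio of the two sides of \eqref{goal} is at most $\exp(-\int z+O(\zeta T))\le1$.

In the remaining case $A=\{1,\dots,m\}$, $\kappa_{m+1}<c_0/10$, and $\tau:=\max_{i>m}(T-t_i)<T/10$. The class $\mathcal C$ lies in an $F_m$-class $\mathcal C_0$, and \eqref{win} gives
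$$X_1(n_1)\nu(\mathcal C_0)=X_1(n_1)\prod_{i\le m}\Big(|J_{i+1}|\binom{n_i}{n_{i+1}}\Big)^{-1}\ll e^{-(b_1+\dots+b_m)T}.$$
This proves \eqref{goal} if $m=k$, so let $m<k$. Given $\mathcal C_0$, the colours of the other $n_{m+1}$ points follow a mixture of laws. Each is the law of independent colours $j>m$ with probabilities $\lambda_j/\Lambda_{m+1}$, conditioned on a type of probability $\asymp T^{-(k-m)/2}$. By goodness, at most half of these points lie in $(T-\tau,T]$. The rest take any prescribed type with probability $\ll T^{-(k-m)/2}$. So on $(T-\tau,T]$ the conditional law is at most a constant times the independent law. Using goodness again, and then \eqref{z} for both $F$ and $F_m$, we obtain
\begin{align*}
\frac{\nu(\mathcal C)}{\nu(\mathcal C_0)}&\ll\exp\Big(-\int_{T-\tau}^T\big(\Ent(\bv\lambda,\pi_F(t))-\Ent(\bv\lambda,\pi_{F_m}(t))\big)\,dt+O(\zeta\tau)\Big)\\
&=\exp\Big(-\int_{T-\tau}^T\big(|B(t)|-m+z(t)-\kappa_{m+1}\big)\,dt+O(\zeta\tau)\Big)\le\exp\Big(-\sum_{i>m}(T-t_i)\Big).
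\end{align*}
The last step holds for small $\zeta$ because $z(t)\ge c_0$ on $(T-\tau,T]$. This proves \eqref{goal}, and with it the theorem.
\end{proof}

\end{document}
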